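\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\P{\mathbb P}\def\A{\mathbb A}
\def\O{\mathcal O}\def\GL{{\rm GL}}\def\Diag{{\rm Diag}}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cI{\mathcal I}\def\cL{\mathcal L}
\def\cP{\mathcal P}\def\cQ{\mathcal Q}\def\cV{\mathcal V}\def\cY{\mathcal Y}\def\cZ{\mathcal Z}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\noindent{\bf Proof:}}{$\Box$\vspace{2ex}}

\title{Uniform finiteness theorems for ternary forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\geq4$ and let $K$ be a number field. We prove that the number of $\GL_3(\O_K)$-orbits of ternary $n$-ic forms with a given nonzero discriminant is bounded by a power of the norm of that discriminant and of the discriminant of $K$. We deduce this from an analogue of Evertse's bound for the unit equation: at a suitable level, the moduli space of smooth plane curves of degree $n$ has at most $C^{|S|}$ $S$-integral points, where $C$ depends only on $n$. There is no exceptional locus, and Faltings' theorem is not used.
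\end{abstract}

\section{Introduction}

Birch and Merriman \cite{BM} proved that integral binary forms of given degree and nonzero discriminant lie in finitely many $\GL_2(\Z)$-orbits. Their theorem rests on the unit equation, so Evertse's uniform bound for that equation \cite{Ev} leads to good bounds for the number of orbits; see \cite{BEG}. Janbazi and Shankar \cite{JS} proved the corresponding finiteness theorem for ternary forms, using Faltings' theorem in place of the unit equation. Their theorem shows that ternary forms can be ordered by discriminant. In this article, we prove that the resulting counting function grows at most polynomially.

For a ring $R$, let $V_n(R)$ be the set of ternary $n$-ic forms over $R$, with the action $\gamma\cdot f(v)=f(v\gamma)$ of $\GL_3(R)$. Let $\Delta\in\Z[V_n]$ be the discriminant. We write $d_K$ for the discriminant of a number field $K$.

\begin{theorem}\label{thm1}
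Let $n\geq4$, let $K$ be a number field, and let $0\neq D\in\O_K$. The elements of $V_n(\O_K)$ with discriminant $D$ lie in at most $|2d_KN_{K/\Q}(D)|^c$ orbits of $\GL_3(\O_K)$, where $c$ depends only on $n$ and $[K:\Q]$. In particular, the number of $\GL_3(\Z)$-orbits on $V_n(\Z)$ with $0<|\Delta|\leq X$ is $O(X^{c+1})$.
\end{theorem}

Throughout, $S$ is a finite set of places of $K$ that includes the infinite ones, and $N_S$ is the product of the norms of its primes. A form $f\in V_n(\O_{K,S})$ has {\it good reduction outside $S$} if $\Delta(f)$ is an $S$-unit.

\begin{theorem}\label{thm2}
Let $n\geq4$. The elements of $V_n(\O_{K,S})$ with good reduction outside $S$ lie in at most $|2d_KN_S|^c$ orbits of $\GL_3(\O_{K,S})$, where $c$ depends only on $n$ and $[K:\Q]$.
\end{theorem}

Both results come from a bound which sees neither the field nor the sizes of the primes. Let $C_f$ be the plane curve $f=0$, and let $X_f\subset\P^3$ be the surface $w^n=f$. In \S2.1 we attach to $f$ an extension $K_m(f)/K$, of degree bounded in terms of $n$ and $m$. It is cut out by the Galois action on finite quotients of $\pi_1(C_f)$ and $H^2(X_f)$, and it plays the role of the splitting field of a binary form.

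\begin{theorem}\label{thm3}
For every $n\geq4$ there are constants $m$ and $C$ with the following property. For all $K$ and $S$, the forms $f\in V_n(\O_{K,S})$ with good reduction outside $S$ and $K_m(f)=K$ lie in at most $C^{|S|}$ orbits of $\GL_3(\overline K)$.
\end{theorem}

\begin{remark}{\rm
{\bf (1).} Polynomial bounds are known for elliptic curves \cite{BS}. There are effective finiteness theorems for hyperelliptic curves \cite{vK} and plane quartics \cite{Ja}, where the problem reduces to unit equations. We know of no such reduction for plane curves of arbitrary degree.

\vspace{.05in}
\noindent{\bf (2).} Only the counting of number fields makes Theorem \ref{thm2} weaker than Theorem \ref{thm3}. Fix $K$. If, as is expected, $K$ has $O_\epsilon(N_S^\epsilon)$ extensions of each fixed degree unramified outside $S$, then our proof gives $O_\epsilon(N_S^\epsilon)$ in Theorem \ref{thm2}.

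\vspace{.05in}
\noindent{\bf (3).} We do not compute the constants, and we obtain no bound on the heights of the forms. Nor do we treat forms in four or more variables, where finiteness is conjectured \cite{JL} and non-density is known in a range of cases \cite{LV}.
}\end{remark}

The proof of Theorem \ref{thm3} has three steps.
\begin{enumerate}
\item When a non-isotrivial family of smooth plane curves degenerates into the boundary of the moduli space, its monodromy group drops to a subgroup of infinite index.
\item Consequently, on deep covers of any subvariety of the moduli space, the boundary falls into many pieces. We can therefore find many sections that vanish to high order on any one piece, uniformly as the subvariety moves.
\item With these sections, the subspace theorem confines the heights of integral points to $C^{|S|}$ dyadic intervals, and a determinant argument bounds the number of points in each interval.
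\end{enumerate}
The idea of splitting the boundary in \'etale covers is that of Corvaja and Zannier's proof of Siegel's theorem \cite{CZ}; see \cite{Au,Le} for their method in higher dimension. Towers of covers were combined with the determinant method in \cite{ELV,BrM}.

The main difficulty is Step 1, which must hold for {\it every} family, however small its monodromy. If the limit curves are singular, it follows from the irreducibility of the monodromy. But plane curves also have smooth limits that are not planar, in infinitely many degrees \cite{DS}. We do not need to classify them. Such a limit lies on a degeneration of $\P^2$ of the kind studied in \cite{Ba,Ma}. If this surface is rational, we use Donaldson's theorem to control the vanishing cycles of $X_f$. If it is ruled over a curve of positive genus, the ruling defines a correspondence on the limit curve. We show that a failure of Step 1 would deform this correspondence to a plane curve, where it would have too many fixed points.

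\section{The moduli space of ternary forms}

In this section, we define the covers of the moduli space that we use, and record some facts on monodromy. Fix $n\geq4$, put $g=(n-1)(n-2)/2$, and let $U\subset V_n$ be the complement of $\Delta=0$.

\subsection{Level structures}

In characteristic zero, $\GL_3$ acts properly on $U$ with finite stabilizers \cite[\S4.2]{GIT}. Let $M=U/\GL_3$ be the affine geometric quotient over $\Q$. Choose a closed embedding $j:M\to\A^\ell$ whose coordinates lie in $\Z[V_n][1/\Delta]$. If $f$ has good reduction outside $S$, then $j(f)\in\O_{K,S}^\ell$. Over $\C$, the curve $C_f$ determines $j(f)$ \cite[Proposition 12]{JS}.

Let $\pi$ be the fundamental group of a closed surface of genus $g$. For $m\geq3$, let $\pi_{(m)}$ be its quotient by the intersection of all normal subgroups of index at most $m$. A {\it level-$m$ structure} on $f$ consists of an outer isomorphism $\pi_1(C_f)_{(m)}\cong\pi_{(m)}$ and a basis of $H^2(X_f,\Z/m!)$. These structures form a finite \'etale cover $U_m\to U$ over $\Z[1/(n\cdot m!)]$; see \cite[\S5]{DM}. It is a torsor under
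\[
\Gamma_m={\rm Out}(\pi_{(m)})\times\GL_{b_2(X_f)}(\Z/m!).
\]
We let $K_m(f)$ be the field of definition of the points of $U_m$ over $f\in U(K)$.

Put $M_m=U_m/\GL_3$, which is finite over $M$. By the lemma of Minkowski and Serre, an element of $\GL_3$ that fixes $f$ and a level-$3$ structure acts trivially on $C_f$ and on $H^2(X_f,\Z)$. Hence $\ker(\Gamma_m\to\Gamma_3)$ acts freely on $M_m$, and $M_m\to M_3$ is a Galois \'etale cover of a union of components.

\subsection{Monodromy and periods}

Consider a cohomology group $H$ of a smooth projective family over a smooth connected complex variety $Y$. Its {\it connected monodromy group} $G$ is the identity component of the Zariski closure of the monodromy. It is semisimple \cite[4.2.9]{De1}. After a finite \'etale cover of $Y$ the monodromy lies in $G$, and by \cite[1.13]{De2} we have
\begin{equation}\label{eq:deligne}
H_\C=\bigoplus_i A_i\otimes W_i,
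\end{equation}
where the $A_i$ are polarized complex variations of Hodge structure on distinct irreducible local systems, and the $W_i$ are constant complex Hodge structures.

The $2$-form $\omega=(x\,dy\,dz+y\,dz\,dx+z\,dx\,dy)/w^3$ on $X_f$ is holomorphic, and has no zeros off the curve $w=0$. It spans a full eigenspace for the action of $\mu_n$ on $H^{2,0}(X_f)$. (Cyclic covers were used to study monodromy in this way by Carlson and Toledo \cite{CT}.)

\begin{lemma}\label{lem:omega}
Let $f:Y\to U$ be a morphism with $j\circ f$ nonconstant. Then $\omega$ has period zero on every $G$-invariant class in $H_2(X_f,\C)$.
\end{lemma}
\begin{proof}
By \eqref{eq:deligne}, $H^2(X_f,\C)$ is the sum of its $G$-invariant part and a complementary subvariation, both stable under $\mu_n$. The line spanned by $\omega$ lies in one of them. In Griffiths' description of the cohomology of a hypersurface, the derivative of $\omega$ in the direction $\tau\in V_n$ has as its $(1,1)$-part a nonzero multiple of $w^{n-4}\tau$, taken modulo the Jacobian ideal of $w^n-f$. This vanishes only if $\tau$ is tangent to the $\GL_3$-orbit of $f$. So the line is not constant. It therefore lies in the complement, which annihilates the invariant homology classes.
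\end{proof}

\section{Monodromy results for degenerating families}

The goal of this section is the following result.

\begin{theorem}\label{thm:mono}
Let $T\to R$ be a smooth morphism from a complex variety to a smooth curve, with irreducible fibers $Y_t$, and let $0\in R$. Let $f:T\setminus Y_0\to U$ be a morphism such that $j\circ f$ is nonconstant on the general fiber and has a pole along $Y_0$. Let $\pi_1(Y_0)\to\pi_1(Y_t)$ be the map that pushes loops into a nearby fiber. Then the index of the image of $\pi_1(Y_0)$ in the image of $\pi_1(Y_t)$ in $\Gamma_m$ tends to infinity with $m$.
\end{theorem}

Throughout this section, we suppose that the index is bounded. We may shrink $T$ around the generic point of $Y_0$. We may also make a generically finite base change of $T$, followed by one of $R$ that restores our hypotheses (Abhyankar's lemma). These operations replace both monodromy groups by subgroups of finite index. Our assumption has the following consequence.

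\medskip
\noindent$(*)$\quad{\it In ${\rm Out}(\widehat{\pi_1(C_f)})$, the closure of the monodromy of $Y_0$ is open in the closure of the monodromy of $Y_t$. On $H^1(C_f)$ and on $H^2(X_f)$, the two varieties have the same connected monodromy group $G$.}
\medskip

The same holds with $C_f$ replaced by a family of finite \'etale covers of it, since the profinite monodromy groups then change only by passing to open subgroups, finite extensions and quotients.

\subsection{The limit surface}

First, the stable limit of $C_f$ at a general point of $Y_0$ is smooth. Otherwise, a subgroup of finite index in $\pi_1(Y_0)$ fixes the conjugacy class of a vanishing loop. Surface groups are conjugacy separable \cite{St}, so by $(*)$ a subgroup of finite index in $\pi_1(Y_t)$ fixes it too. This is impossible, since the monodromy of a non-isotrivial algebraic family of smooth curves preserves no essential multicurve \cite[\S3]{Mc}.

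The constructions below are made over the local ring of $T$ at the generic point of $Y_0$, and then spread out. After shrinking, we may assume that they are topologically locally trivial along $Y_0$. We study them on a general curve through a very general point of $Y_0$, with local parameter $t$. A subscript $0$ denotes the fiber at that point.

\begin{lemma}\label{lem:limit}
After a base change, $(\P^2,C_f)$ extends to a flat projective family $(\cP,\cC)$, with $\cP$ normal, such that $P_0$ is reduced and irreducible and $C_0$ is a smooth ample divisor in the smooth locus $P^\circ$ of $P_0$.

Let $P$ be the normalization of $P_0$, and let $p:\Sigma\to P$ be a resolution that is an isomorphism over $P^\circ$. Then $K_\Sigma\cdot C_0=-3n$, the surface $\Sigma$ is birationally ruled with irregularity $q<g$, and $R^1p_*\O_\Sigma$ has length at most $q$. If $q>0$, then at most one $p$-exceptional curve dominates the base of the ruling.
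\end{lemma}
\begin{proof}
After a base change, the pair has a stable limit \cite{Ko2}. This is a normal projective family $\cQ$ with reduced fiber $Q_0$, such that $(\cQ,\cC+Q_0)$ is log canonical and $K_\cQ+\cC$ is relatively ample. By adjunction, the normalization of $\cC$ is a family of stable curves, and so it is smooth. Hence the only log canonical centers in $\cC$ are $\cC$ and the irreducible curve $C_0=\cC\cap Q_0$, and $C_0$ is normal \cite[\S4.4]{Ko1}. An intersection of centers is a union of centers, and only two branches of the boundary can pass through the generic point of $C_0$. Therefore $\cC$ meets only one component $Q_1$ of $Q_0$, and it meets no double curve. Thus $Q_0$ is normal near $C_0$, and $C_0$ has genus $g$. Since $K_\cQ+\cC$ has degree $2g-2$ on $C_0$, the different on $C_0$ vanishes. So $Q_0$ is smooth along $C_0$.

The Cartier divisor $\cC$ is relatively ample on itself, and so it is relatively semiample by the Zariski--Fujita theorem. The associated contraction $\cQ\to\cP$ gives the first assertion.

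As $C_0^2=n^2$, adjunction gives $K_\Sigma\cdot C_0=-3n$. Hence $\Sigma$ is birationally ruled and $H^2(P,\O)=0$. The Leray sequence then bounds the length of $R^1p_*\O_\Sigma$ by $q$. This length is at least the sum of the genera of the exceptional curves, which proves the last assertion. Finally, suppose that $q=g$. Then $C_0$ is a section of the ruling, and so is the horizontal exceptional curve if there is one. On a smooth model, $(K_\cQ+\cC)|_{Q_1}$ pulls back to $K+C_0+\sum a_iE_i$, with $a_i\leq1$ and the $E_i$ exceptional over $P$. This divisor is big, but has degree at most $0$ on the fibers of the ruling, a contradiction.
\end{proof}

Let $\cL^{[k]}$ be the divisorial sheaf on $\cP$ extending $\O(k)$. After adjoining $t^{1/n}$, the surfaces $X_f$ extend to the family ${\rm Spec}\bigoplus_{k=0}^{n-1}\cL^{[-k]}$. Its fiber $X_0$ is irreducible and is smooth over $P^\circ$. We rescale $\omega$ by a power of $t$ so that it has a nonzero limit $\omega_0$. Over $P^\circ\setminus C_0$, the form $\omega_0$ has no zeros or poles.

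\subsection{Rational limit surfaces}

\begin{lemma}\label{lem:normal}
Suppose that $q=0$. Then $X_0$ is normal and singular. For each singular point $x$, with Milnor fiber $F_x$, the stabilizer of $x$ in $\mu_n$ acts on $H_2(F_x,\C)$ without multiplicities.
\end{lemma}
\begin{proof}
The singularities of $P$ are rational, so their links are rational homology spheres. Let $N$ be the complement in $P_0$ of small neighborhoods of its singular points. Write $\Sigma=N\cup N'$, and write the nearby fiber as $\P^2=N\cup F$. Both decompositions split $H_2(-,\Q)$. As $C_0\subset N$, we get $b_2(N)=1$ and $b_2(F)=0$. So $N'\cup(-F)$ is a closed negative definite $4$-manifold. Let $s$ be its second Betti number, so that $\Sigma$ has signature $1-s$.

Let $\mathcal G$ be the reflexive extension to $P$ of $\cL^{[k]}|_{P^\circ}$. Choose $\Sigma$ so that $L=p^*\mathcal G/{\rm torsion}$ is invertible. Then $p_*L=\mathcal G$, and $R^1p_*L=0$ because $L$ is relatively generated by global sections. The spin$^c$ structures defined by $L$ on $\Sigma$ and by $\O(k)$ on $\P^2$ agree on $N$. They therefore glue to one on $N'\cup(-F)$, with $c_1^2=(2L-K_\Sigma)^2-(2k+3)^2$. By Donaldson's theorem \cite{Do}, the intersection form of this manifold is diagonal, and so $c_1^2\leq-s$. Riemann--Roch now gives
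\[
\chi(\mathcal G)=\chi(L)=\frac{(2L-K_\Sigma)^2-(1-s)}8\leq\frac{(2k+3)^2-1}8=\chi(\cL^{[k]}|_{P_0}).
\]
(Compare the use of Floer homology for cuspidal curves in \cite{BL}.) But $\cL^{[k]}|_{P_0}$ is a subsheaf of finite colength in $\mathcal G$. So the two are equal for every $k$, and $P_0$ and $X_0$ are normal.

Milnor fibers of normal surface singularities have $b_1=0$ \cite{GS}. Hence each Milnor fiber $F_z$ of $P_0$ has Euler characteristic $1$. If $x\in X_0$ lies over $z$, then its stabilizer acts freely on $F_x$ with quotient $F_z$. By the Lefschetz formula, $H_0(F_x)\oplus H_2(F_x)$ is the regular representation of the stabilizer. This proves the last assertion. It also shows that a smooth point $x$ over a singular point $z$ would have trivial stabilizer, which is absurd. So if $X_0$ were smooth, then $P_0$ would be a smooth rational surface with $b_2=1$. Then $\cP$ would be a $\P^2$-bundle, and $j\circ f$ would have no pole.
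\end{proof}

\begin{proposition}\label{prop:q}
We have $q>0$.
\end{proposition}
\begin{proof}
Suppose that $q=0$. A subgroup of finite index in $\pi_1(Y_0)$ acts on $H_2(F_x,\C)$ and commutes with the stabilizer of $x$. By Lemma \ref{lem:normal}, it acts through an abelian group. Since $G$ is semisimple, $(*)$ shows that $G$ acts trivially on the image of $H_2(F_x,\C)$ in $H_2(X_t,\C)$. By Lemma \ref{lem:omega}, the form $\omega_t$ is exact on every $F_x$, for all small $t\neq0$.

Let $\widetilde N$ be the complement of the $F_x$. The class of $\omega_t$ comes from $H^2(\widetilde N,\partial\widetilde N)$. Hence $\int_{X_t}\omega_t\wedge\overline\omega_t$ is the value of a fixed Hermitian form on the restriction of this class to $\widetilde N$, and that restriction converges as $t\to0$. By Fatou's lemma, $\omega_0$ is square integrable. As it generates the canonical sheaf at each $x$, these singularities are Gorenstein and rational \cite{La}. So they are rational double points.

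For a smoothing of an isolated hypersurface singularity of dimension two, the relative dualizing module modulo exact K\"ahler forms is a free $\C\{t\}$-module, and its elements are determined by their periods on the Milnor fibers \cite{Gr}. Thus $\omega$ is an exact K\"ahler form at $x$. But every K\"ahler $2$-form is a multiple of $\omega$ by an element of the Jacobian ideal, which is a proper ideal. This is a contradiction.
\end{proof}

\subsection{Irrational limit surfaces}

Let $\Sigma\to B$ be the ruling. The map $C_0\to B$ has degree at least $2$, since $q<g$. We make $B$ an orbifold by attaching to each $b\in B$ the gcd $\mu_b$ of the multiplicities of those components of the fiber that meet $C_0$.

Let $B'\to B$ be a connected orbifold \'etale cover of degree $d$ by a smooth curve. The normalized pullback of $\Sigma$ is \'etale over a neighborhood of $C_0$; let $\Sigma'$ be a resolution of it. The preimage $C'$ of $C_0$ is smooth, and it is connected because it is big and nef. We have $K_{\Sigma'}\cdot C'=-3nd$. The \'etale cover $C'\to C_0$ deforms to $C'_t\to C_t$. Write $\phi:C'\to B'$ for the projection, and define a nonzero reduced divisor $\Theta$ on $C'\times C'$ by
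\[
C'\times_{B'}C'=\Diag+\Theta.
\]

\begin{lemma}\label{lem:corr}
{\rm (a)} The line bundle $\phi^*K_{B'}(-\Diag)$ has negative degree on every component of $\Theta$.

{\rm (b)} No nonempty union of components of $\Theta$ is a limit of effective divisors on $C'_t\times C'_t$.
\end{lemma}
\begin{proof}
Let $\Theta_1$ be a component of $\Theta$, of degree $\delta$ over each factor. Its normalization has two maps $p_1,p_2$ to every relative model $\Sigma''$ dominated by $\Sigma'$. Let $i$ be the length of the subscheme on which they agree, and consider
\[
2i+\deg p_1^*K_{\Sigma''/B'}+\deg p_2^*K_{\Sigma''/B'}.
\]
This vanishes when $\Sigma''$ is a $\P^1$-bundle. Now blow up a point through which $p_1$ and $p_2$ pass with local orders $a_1$ and $a_2$. The sum of the last two terms increases by $a_1+a_2$, while the local order of contact drops by at most $\min(a_1,a_2)$. So the expression is nonnegative for $\Sigma'$. That is,
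\begin{equation}\label{eq:fixed}
\Theta_1\cdot\Diag\geq\delta\,(3nd+\deg\phi^*K_{B'}).
\end{equation}
This proves (a).

On $C'_t\times C'_t$, the line bundle $(\O(1)\boxtimes\O(1))(-\Diag)$ is generated outside $C'_t\times_{C_t}C'_t$ by the $2\times2$ minors of the plane coordinates of the two points. No component of $\Theta$ lies in $C'\times_{C_0}C'$. So the bundle would have nonnegative degree on any deformation as in (b). By \eqref{eq:fixed}, each $\Theta_1$ contributes at most $2nd\delta-3nd\delta<0$ to this degree.
\end{proof}

\begin{lemma}\label{lem:persist}
Suppose that $W\subset\phi^*H^1(B',\C)$ is a complex Hodge substructure of $H^1(C'_t,\C)$ for all small $t$. Then at $t=0$ the forms in $W^{1,0}$ have a common zero on $B'$.
\end{lemma}
\begin{proof}
Suppose not. The dimension of $W^{1,0}$ is determined by the signature of the polarization on $W$, so it is independent of $t$. We can therefore choose holomorphic families of forms $\eta_1,\eta_2$ on $C'_t$, with classes in $W$, which at $t=0$ have no common zero on $B'$.

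The curve $\Diag+\Theta$ is connected by \eqref{eq:fixed}, and its two maps to $B'$ agree. So the integrals $u_i(z,z')=\int_z^{z'}\eta_i$ are single-valued near this curve in the total space of the family $C'_t\times C'_t$. They vanish on the diagonal, and so they define a section of $\O(-\Diag)^{\oplus2}$. At $t=0$, its zero scheme is $\Theta$.

Suppose that the zero scheme is a relative Cartier divisor modulo $t^k$. Locally one component of the section, say $u_1$, cuts out $\Theta$, and $u_2=au_1+t^kb$. The functions $b$ glue to a section of
\[
\bigl(\O(-\Diag)^{\oplus2}/\O(\Theta)\bigr)|_\Theta\cong\O(-2\Diag-\Theta)|_\Theta\cong\phi^*K_{B'}(-\Diag)|_\Theta.
\]
This section vanishes by Lemma \ref{lem:corr}(a). By induction on $k$, the zero scheme is flat in $t$. This contradicts Lemma \ref{lem:corr}(b).
\end{proof}

\begin{proposition}\label{prop:isotrivial}
The curves $B'$ form an isotrivial family along $Y_0$.
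\end{proposition}
\begin{proof}
Let $B''\to B'$ be a finite abelian \'etale cover, and let $C''$ be the corresponding cover of $C'$. Apply \eqref{eq:deligne} to $H^1(C''_t)$ on a finite cover of $Y_t$. Since only two Hodge types occur, one of $A_i$ and $W_i$ has a single type. Let $H^+$ be the sum of the terms in which $A_i$ has two types. Every $G$-submodule of $H^+$ is a subvariation, and the remaining terms have unitary monodromy.

By $(*)$, the subspace $H^1(B'',\C)$ is $G$-stable. It therefore splits as $W\oplus W'$, where $W\subset H^+$ and $W'$ is unitary. On $Y_0$, the spaces $W$ and $W'$ are sums of distinct isotypic components. So they are orthogonal subvariations there, and $W'$ has zero Higgs field. By Lemma \ref{lem:persist}, $W^{1,0}$ has a common zero. The sets of common zeros are invariant under the deck group, and their images in $B'$ decrease as $B''$ grows. Hence a single point $x\in B'$ lies under common zeros for all $B''$.

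Let $\sigma\in H^1(B',T_{B'})$ be the Kodaira--Spencer class of a tangent vector to $Y_0$. For a unitary character $\rho$ of $\pi_1(B')$, it pairs $H^0(K_{B'}\otimes\rho)$ with $H^0(K_{B'}\otimes\rho^{-1})$. Let $k_\rho\in H^0(K_{B'}\otimes\rho)$ represent evaluation at $x$ with respect to the $L^2$ inner product. If $\rho$ has finite order, then $k_\rho$ is orthogonal to $W^{1,0}$, and so it lies in $W'$. Thus
\begin{equation}\label{eq:kernel}
\sigma(k_\rho,\cdot)=0.
\end{equation}
This holds in particular for $k=k_1\neq0$, and by continuity it holds for all $\rho\neq1$.

Take a unit vector $\alpha\in H^0(K_{B'})$, and let $\rho_s$ be the monodromy of $d+s(\overline\alpha-\alpha)$. As the real number $s$ tends to $0$, the spaces $H^0(K_{B'}\otimes\rho_s^{\pm1})$ converge to $\alpha^\perp$. Indeed, integrating $\bar\partial\eta\pm s\overline\alpha\wedge\eta=0$ gives one inclusion, and the dimensions agree. So $k_{\rho_s}$ converges to $k-\langle k,\alpha\rangle\alpha$. Now \eqref{eq:kernel} gives $\langle k,\alpha\rangle\sigma(\alpha,\beta)=0$ for all $\beta\perp\alpha$. By continuity, $\sigma(\alpha,\beta)=0$ whenever $\alpha\perp\beta$. For general $\beta$, the space $H^0(K_{B'})$ is spanned by $\beta^\perp$ and $k$. Hence $\sigma$ vanishes on $H^0(K_{B'})^{\otimes2}$. The period map of $B'$ is therefore constant, and the claim follows from Torelli's theorem.
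\end{proof}

We can now finish the argument.

\medskip
\noindent{\bf Proof of Theorem \ref{thm:mono}:}
Suppose first that $q\geq2$ or that some $\mu_b>1$. Then we can choose $B'$ of genus at least $2$. The map $\phi_*:\pi_1(C')\to\pi_1(B')$ is surjective, since $C'$ stays connected in all \'etale covers of $B'$. By Proposition \ref{prop:isotrivial}, a subgroup of finite index in $\pi_1(Y_0)$ preserves $\phi_*$ up to conjugacy. A surface group is residually finite, and its outer automorphism group injects into that of its profinite completion \cite{Gro}. So by $(*)$, the fundamental group of some finite \'etale cover $Y'$ of $Y_t$ also preserves $\phi_*$ up to conjugacy. As $\pi_1(B')$ has trivial center, $\phi_*$ extends to the fundamental group of the total space $\cC'$ of the family over $Y'$.

Every character $\rho$ pulled back from $\pi_1(B')$ has $H^1(\cC',\rho)\neq0$. By Arapura's theorem \cite{Ar}, a positive-dimensional torus of characters with this property is pulled back by a morphism from $\cC'$ to a smooth curve $B^*$. We obtain a map $C'_t\to B^*$ such that $H^1(B^*)$ contains $\phi^*H^1(B')$. It is therefore nonconstant, and it has degree at least $2$ because the family over $Y'$ is not isotrivial.

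This holds for all small $t\neq0$. By the theorem of de Franchis, after a base change these maps can be chosen in a family over a punctured disc. Since $C'_t$ has good reduction, so does its quotient, and the maps specialize to a finite map $C'\to B_0^*$ of smooth curves \cite[Corollary 4.10]{LL}. The inclusion on $H^1$ shows that $\phi$ factors through $B^*_0$. Thus $C'\times_{B_0^*}C'-\Diag$ is a nonempty union of components of $\Theta$ that deforms with $t$. This contradicts Lemma \ref{lem:corr}(b).

It remains to treat the case where $q=1$ and all $\mu_b=1$. The classes in $H_2(\Sigma,\Q)$ that are orthogonal to the exceptional curves are represented by cycles in $P^\circ$. These can be moved into $\P^2$ without changing their intersection numbers, so they form a space of dimension one. Hence $C_0$ and the exceptional curves form a basis of $H_2(\Sigma,\Q)$. It follows that some exceptional curve $E$ is horizontal, and $E$ is unique by Lemma \ref{lem:limit}. Counting ranks, we see that each fiber has exactly one non-exceptional component. This component has multiplicity $\mu_b=1$, so blowing down the others gives a $\P^1$-bundle over $B$.

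On this bundle, $E$ is disjoint from $C_0$, so it is the negative section. Adjunction on $E$ and $C_0$ gives $K+\frac3nC_0\equiv-E$. Let $\widetilde E$ be the reduced preimage of $E$ in the normalized cyclic cover; it is \'etale over $E$. Then $\omega_0$ has a simple pole along $\widetilde E$, and its residue is a nonzero holomorphic $1$-form. The tubes over $1$-cycles of $\widetilde E$ lie over $P^\circ$, so they persist in $X_t$, and $\omega_t$ has a nonzero period on one of them. Their monodromy along $Y_0$ is finite by Proposition \ref{prop:isotrivial}. By $(*)$ they are $G$-invariant, which contradicts Lemma \ref{lem:omega}. $\Box$

\section{Counting results for ternary forms}

In this section, we prove Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}. Absolute values $\|\cdot\|_v$ are normalized to give absolute heights. For $y\in M_3(K)$, put $\lambda_v(y)=\log\max(1,\|j(y)\|_v)$ and $h(y)=\sum_v\lambda_v(y)$. Define
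\[
\cI_m(K,S)=\{y\in M_3(K):\ j(y)\in\O_{K,S}^\ell\mbox{ and $y$ lifts to }M_m(K)\}.
\]
On this set, $h(y)=\sum_{v\in S}\lambda_v(y)$. We write $s=|S|$. All constants are independent of $K$ and $S$, and $O_v(1)$ denotes local errors whose sum over $v$ is $O(1)$. We freely replace $K$ by an extension of bounded degree, which multiplies $s$ by a bounded factor.

\subsection{Sections with large vanishing at the boundary}

Let $\cB$ be an irreducible projective variety over $\overline\Q$. Let $\cY\subset\cB\times M_3$ be a subvariety whose geometric generic fiber over $\cB$ is irreducible of dimension $e\geq1$. By \cite[Theorem 2.1 and \S4]{AK}, the map $\cY\to\cB$ is birational to an equidimensional toroidal morphism $\cZ\to\overline\cB$ of projective varieties. We may take $\overline\cB$ smooth, and $\cZ$ simplicial with normal boundary components. We may also assume that $\cZ$ maps to $\cB\times\P^\ell$, and that the pullback $H$ of the hyperplane at infinity is supported on the boundary. Then $\lambda_v$ is a Weil function for $H$. Fix a very ample divisor $A$ on $\cZ$.

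The normalization of $\cZ$ in the pullback of $M_m\to M_3$ is again toroidal and equidimensional over $\overline\cB$. By \cite[Proposition 5.1]{AK}, after a finite base change and normalization it becomes flat and toroidal, with reduced fibers, over a smooth base. Its Stein factorization is then \'etale over that base. Let $\cZ'\to\cB'$ be a connected component, mapped to its Stein factorization. The geometric generic fiber is irreducible, and its Galois group $\Lambda_m$ over the generic fiber of $\cZ$ acts on $\cZ'$ over $\cB'$.

\begin{lemma}\label{lem:split}
Given $J$, the following holds for all large $m$. For each component $E$ of $H$, and in every geometric fiber of $\cZ'\to\cB'$, each connected component of the preimage of $E$ has at least $J$ conjugates under $\Lambda_m$.
\end{lemma}
\begin{proof}
The toric charts show that the components of the preimage of $E$ are normal and disjoint, and that each is flat with reduced fibers over its image. Their Stein factorizations are therefore \'etale over these images. So it suffices to consider a general point of the image of $E$, and to count irreducible components of the fiber there.

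Suppose that this image is a divisor. Restrict to a general transversal curve $R$, and make a base change so that $E$ has multiplicity one. Let $Y_0$ be a dense open subset of a component of the fiber lying over $E$. The number of conjugates is then the index of the monodromy of $Y_0$ in that of the nearby fiber. After a generically finite base change that lifts the family to $U$, Theorem \ref{thm:mono} shows that this index tends to infinity.

Otherwise $E$ dominates the base. In a general fiber $Z_b$, the number of conjugates is the index of the monodromy of a punctured tubular neighborhood of the general part of a component of $E_b$. Blow up this component times $0$ in $Z_b\times\A^1$, and apply Theorem \ref{thm:mono} with $Y_0$ open in the exceptional divisor.
\end{proof}

For large $a$, the direct image $\cV$ of $\O(aA)$ on $\cB'$ is a globally generated vector bundle. Let $r$ be its rank. We fix adelic metrics on $\cV$ and $\O(A)$.

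\begin{proposition}\label{prop:bases}
Let $\kappa$ be a positive integer. For some $m$ and $a$, and after a finite base change of $\cB'$, there are finitely many rational frames of $\cV$ with the following property. For every $K$-point $z$ of a fixed dense open subset of $\cZ'$ and every place $v$, one of the frames $\psi_1,\ldots,\psi_r$ is $v$-adically bounded, with bounded inverse, at the image of $z$ in $\cB'$, and satisfies
\begin{equation}\label{eq:small}
\log\|\psi_i(z)\|_v\leq-a\kappa\lambda_v(z)+O_v(1)\qquad(1\leq i\leq\lceil r/2\rceil).
\end{equation}
\end{proposition}
\begin{proof}
Write $H\leq E_1+\cdots+E_p$, where the $E_i$ are Cartier multiples of the components of $H$. Choose an integer $c\geq1$ such that every $cA-p\kappa E_i$ is ample. Choose $m$ by Lemma \ref{lem:split}, with $J=4c^e$. Take $a$ so large that the higher direct images of $\O(acA)$ and of the $\O(a(cA-p\kappa E_i))$ vanish, and that the direct image of $\O(acA)$ has rank at most $2c^er$.

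Let $F$ be an algebraic closure of the function field of $\cB'$. Let $w$ be any valuation of $F(\cZ'_F)$ that is trivial on $\overline\Q$, with valuation ring $\O_w$, and put $O=\O_w\cap F$. Choose $i$ with $w(E_i)$ maximal, and put $E=ap\kappa E_i$, so that $w(E)\geq a\kappa w(H)$. We claim that the image of $\cV\otimes O$ in $\O_w/(E)$ is generated over $O$ by at most $r/2$ elements.

We may assume that the center of $w$ lies on $E_O$. By the choice of $a$, the module $H^0(E_O,\O(acA))$ has at most $2c^er$ generators. The ring $O$ is strictly henselian, so the connected components of $E_O$ are those of its special fiber. By Lemma \ref{lem:split}, the component containing the center has at least $J$ conjugates. Its module of sections therefore has at most $2c^er/J=r/2$ generators. Multiplying by a section of $\O(a(c-1)A)$ that is a unit at the center, we see that our image is a finitely generated subquotient of this module. The claim follows, since a finitely generated submodule of $O^k$ is free of rank at most $k$.

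Hence $\cV\otimes O$ has a basis in which at least half of the elements satisfy $w(\psi_i)\geq a\kappa w(H)$. On an affine chart that trivializes $\cV$, $A$ and $H$, this says that $\O_w$ contains a certain finite set of functions. These are the coordinates of the chart, the entries of the matrix of the basis and of its inverse, and the quotients of the relevant $\psi_i$ by an equation of $a\kappa H$. The space of valuations is quasi-compact, so finitely many such sets suffice for all $w$. They are defined after a finite base change. Pass to a projective model on which all of these functions are morphisms to $\P^1$. The open sets on which every function in one of the sets is finite then cover the model. So at any point and any place, all functions in one of the sets have logarithmic size at most $O_v(1)$ \cite[\S2.6]{BG}.
\end{proof}

The pullback of an ample divisor under $\cZ\to\cB\times\P^\ell$ is big. Hence there is a constant $c_0$, {\it independent of $m$}, such that points $z=(b,y)$ outside a proper closed subset satisfy
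\begin{equation}\label{eq:height}
h_A(z)\leq c_0(h(b)+h(y))+O(1).
\end{equation}
Here $h(b)\geq0$ is a fixed ample height on $\cB$.

\subsection{The heights of integral points}

Our diophantine input is the interval form of the subspace theorem.

\begin{theorem}[Evertse--Ferretti]\label{thm:EF}
Fix $0<\delta\leq1$ and a finite set of linear forms in $r\geq2$ variables over a number field $k$. There are a constant $C$ and finitely many proper subspaces of $\overline\Q^{\,r}$ with the following property. Let $K\supset k$. For each place $v$ of $K$, choose independent forms $L_{1v},\ldots,L_{rv}$ from the set. Choose reals $c_{iv}$, almost all zero, with $\sum_ic_{iv}=0$ and $\sum_v\max_ic_{iv}\leq1$. Then the numbers $Q\geq C$ for which
\[
\prod_v\max_i\|L_{iv}(x)\|_vQ^{-c_{iv}}\leq Q^{-\delta}
\]
has a solution $x\in K^r$ outside these subspaces lie in at most $C$ intervals $[Q_0,Q_0^C]$.
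\end{theorem}

This is \cite[Theorem 2.3]{EF}, applied with $\delta/2$ to absorb the determinant factor. The exceptional subspace there is unique and is determined by linear dependences among the forms, so it is defined over $k$. Its height is bounded by \cite[Proposition 17.5]{EF}. The list of subspaces is therefore independent of $K$.

\begin{proposition}\label{prop:windows}
There are constants $m$ and $C$ such that the values $h(y)\geq C$, for $y\in\cI_m(K,S)$, lie in at most $C^s$ intervals $[u,2u]$.
\end{proposition}
\begin{proof}
We prove this for the points on any fixed irreducible subvariety $Y\subset M_3$, by induction on its dimension. We may thus discard any fixed proper closed subset. Apply Proposition \ref{prop:bases} with $\cB$ a point and $\kappa\geq6c_0$. Let $x\in\P^{r-1}(K)$ be the image under $\cV$ of a lift of $y$. Then $h(x)=ah_A(y)+O(1)$ is comparable to $h(y)$. The frames are systems of linear forms in $x$, and we may assume that none of the forms vanishes at $x$. By \eqref{eq:small} and \eqref{eq:height}, when $h(y)$ is large we can choose a frame at each $v\in S$ so that
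\[
\sum_{v\in S}\sum_{i=1}^ru_{iv}\geq(r+1)h(x),\qquad u_{iv}:=\log\max\Bigl(1,\frac{\|x\|_v}{\|L_{iv}(x)\|_v}\Bigr).
\]
Choose nonnegative $e_{iv}\in\frac1{4rs}\Z$ with $e_{iv}h(x)\leq u_{iv}$ and $\sum e_{iv}=r+\frac12$. There are at most $C^s$ possibilities for the frames and the $e_{iv}$. Put
\[
\theta=1+\frac1{2r},\qquad Q=e^{\theta h(x)},\qquad c_{iv}=\frac1\theta\Bigl(\frac1r\sum_ke_{kv}-e_{iv}\Bigr).
\]
For $v\notin S$, use the coordinates and put $c_{iv}=0$. The product in Theorem \ref{thm:EF} is then $O(Q^{-1/(2r+1)})$, and that theorem with $\delta=1/(4r)$ gives the result.
\end{proof}

It remains to count the points in one interval. The induction produces moving subvarieties, and so we work with families.

\begin{proposition}\label{prop:gap}
Let $\cB$ be a projective variety over $\overline\Q$, let $\cY\subset\cB\times M_3$ be constructible, and let $c>0$. There are constants $m$ and $C$ such that, for all $u\geq C$ and all $b\in\cB(K)$ with $h(b)\leq cu$, the fiber $Y_b$ contains at most $C^s$ points $y\in\cI_m(K,S)$ with $u\leq h(y)\leq2u$.
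\end{proposition}
\begin{proof}
We use induction on the largest dimension $e$ of a fiber, and then on $\dim\cB$. The case $e=0$ is clear. We may discard proper closed subsets of $\cB$. We may also make generically finite base changes, since outside such a subset $b$ lifts to a point of bounded degree and height $O(u)$. So we may assume that $\cY$ is as in \S4.1, and we may discard proper closed subsets of $\cY$. By \eqref{eq:height}, our points have $h_A\leq c_1u$, with $c_1$ independent of $m$. Apply Proposition \ref{prop:bases} with $\kappa\geq8c_1$.

After a bounded extension of $K$, our points lift to boundedly many fibers of the families $\cZ'\to\cB'$. Fix one of these fibers, over a point $b'$; we may assume that it is integral. Sort its points according to the frame given by Proposition \ref{prop:bases} at each $v\in S$, and according to the integers $\lfloor2s\lambda_v/u\rfloor$. These integers have sum at most $4s$, so there are at most $C^s$ classes. Any points $z_1,\ldots,z_r$ in one class satisfy $\sum_{v\in S}\min_i\lambda_v(z_i)\geq u/2$.

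Suppose that the evaluation map $\cV_{b'}\to\bigoplus_i\O(aA)_{z_i}$ has nonzero determinant. We bound this determinant by \eqref{eq:small} at the places in $S$, and trivially elsewhere. The product formula gives
\[
\frac r2\cdot a\kappa\cdot\frac u2-O(1)\leq a\sum_ih_A(z_i)-h_{\det\cV}(b')\leq rac_1u+O(1),
\]
where the last step uses that $\cV$ is globally generated. This is false for large $u$.

So the evaluations at the points of a class span a proper subspace of the dual of $\cV_{b'}$. Thus the class lies in the zero locus of a nonzero section $\psi\in\cV_{b'}$. By Cramer's rule, we can take $\psi$ to have height $O(u)$ in a fixed rational frame. The images in $M_3$ of these zero loci form a constructible family over $\cB'\times\P^{r-1}$, with fibers of dimension less than $e$. The induction hypothesis, applied at the parameter $(b',\psi)$, completes the proof.
\end{proof}

\subsection{Proofs of the main theorems}

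\noindent{\bf Proof of Theorem \ref{thm3}:}
Each form in question determines a point of $\cI_m(K,S)$, and this point determines its $\GL_3(\overline K)$-orbit. Take $m$ large enough for Proposition \ref{prop:windows}, and for Proposition \ref{prop:gap} with $\cB$ a point and $\cY=M_3$. Then at most $C^s$ points of $\cI_m(K,S)$ have height larger than some fixed constant. The number of elements of $K$ of bounded height is at most exponential in $[K:\Q]$ \cite{LM}. Since $[K:\Q]\leq2s$ and $j$ is finite on $M_3$, there are at most $C^s$ remaining points. $\Box$

\medskip
\noindent{\bf Proof of Theorems \ref{thm1} and \ref{thm2}:}
Put $R=\O_{K,S}$, and let $\mathfrak d\subset R$ be a nonzero ideal. Put $X=|2d_KN_SN(\mathfrak d)|$. We show that the forms in $V_n(R)$ with $\Delta(f)R=\mathfrak d$ lie in $X^{O(1)}$ orbits of $\GL_3(R)$. Here the implied constants depend only on $n$ and $[K:\Q]$. Both theorems are special cases.

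The map $\GL_3\times U\to U\times U$ sending $(\gamma,f)$ to $(\gamma f,f)$ is finite and unramified over $\Q$. It is therefore finite and unramified over $\Z[1/N_0]$, for some multiple $N_0$ of $n\cdot m!$. Let $S'$ consist of $S$ and the primes dividing $N_0\mathfrak d$. An extension of $K$ of bounded degree that is unramified outside $S'$ has discriminant $X^{O(1)}$. So there are $X^{O(1)}$ such extensions \cite{Sc}. The fields $K_m(f)$ are among them, and $2^{|S'|}\leq X^{O(1)}$. Applying Theorem \ref{thm3} to each of these fields, we see that our forms lie in $X^{O(1)}$ orbits of $\GL_3(\overline K)$.

Let $f_0$ and $f$ be two of our forms in one such orbit. The scheme of elements carrying $f_0$ to $f$ is finite and unramified over $\O_{K,S'}$, of bounded degree. So it has a point over a Galois extension $L/K$ of bounded degree that is unramified outside $S'$. For each $L$, the possible $\GL_3(K)$-orbits of $f$ inject into $H^1({\rm Gal}(L/K),{\rm Stab}(f_0)(L))$, which has bounded size. Hence there are $X^{O(1)}$ orbits of $\GL_3(K)$.

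Finally, suppose that $f=\gamma f_0$ with $\gamma\in\GL_3(K)$. The entries of $\gamma^{\pm1}$ satisfy fixed monic equations over the coordinate ring of $U\times U$ over $\Z[1/N_0]$. So they lie in $\mathfrak a^{-1}$, where $\mathfrak a$ is a fixed power of $N_0\mathfrak d$. The lattice $R^3\gamma$ determines the $\GL_3(R)$-orbit of $f$, and it lies between $\mathfrak aR^3$ and $\mathfrak a^{-1}R^3$. Every submodule of $(R/\mathfrak a^2)^3$ is generated by three elements, so there are at most $N(\mathfrak a)^{18}=X^{O(1)}$ such lattices. $\Box$

\begin{thebibliography}{99}\small
\bibitem{AK} D.~Abramovich and K.~Karu, Weak semistable reduction in characteristic 0, {\it Invent. Math.} 139 (2000).
\bibitem{Ar} D.~Arapura, Geometry of cohomology support loci for local systems I, {\it J. Algebraic Geom.} 6 (1997).
\bibitem{Au} P.~Autissier, G\'eom\'etrie, points entiers et courbes enti\`eres, {\it Ann. Sci. \'ENS} 42 (2009).
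\bibitem{Ba} L.~B\u adescu, Normal projective degenerations of rational and ruled surfaces, {\it J. Reine Angew. Math.} 367 (1986).
\bibitem{BEG} A.~B\'erczes, J.-H.~Evertse and K.~Gy\H ory, On the number of equivalence classes of binary forms of given degree and given discriminant, {\it Acta Arith.} 113 (2004).
\bibitem{BM} B.~J.~Birch and J.~R.~Merriman, Finiteness theorems for binary forms with given discriminant, {\it Proc. London Math. Soc.} 24 (1972).
\bibitem{BG} E.~Bombieri and W.~Gubler, {\it Heights in Diophantine geometry}, Cambridge, 2006.
\bibitem{BL} M.~Borodzik and C.~Livingston, Heegaard Floer homology and rational cuspidal curves, {\it Forum Math. Sigma} 2 (2014).
\bibitem{BS} A.~Brumer and J.~H.~Silverman, The number of elliptic curves over $\Q$ with conductor $N$, {\it Manuscripta Math.} 91 (1996).
\bibitem{BrM} Y.~Brunebarbe and M.~Maculan, Counting integral points of bounded height on varieties with large fundamental group, {\it J. Reine Angew. Math.} 807 (2024).
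\bibitem{CT} J.~Carlson and D.~Toledo, Discriminant complements and kernels of monodromy representations, {\it Duke Math. J.} 97 (1999).
\bibitem{CZ} P.~Corvaja and U.~Zannier, A subspace theorem approach to integral points on curves, {\it C. R. Math.} 334 (2002).
\bibitem{De1} P.~Deligne, Th\'eorie de Hodge II, {\it Publ. Math. IH\'ES} 40 (1971).
\bibitem{De2} P.~Deligne, Un th\'eor\`eme de finitude pour la monodromie, in {\it Discrete groups in geometry and analysis}, Birkh\"auser, 1987.
\bibitem{DM} P.~Deligne and D.~Mumford, The irreducibility of the space of curves of given genus, {\it Publ. Math. IH\'ES} 36 (1969).
\bibitem{DS} K.~DeVleming and D.~Stapleton, Smooth limits of plane curves of prime degree and Markov numbers, arXiv:2208.10595.
\bibitem{Do} S.~K.~Donaldson, The orientation of Yang--Mills moduli spaces and 4-manifold topology, {\it J. Differential Geom.} 26 (1987).
\bibitem{ELV} J.~Ellenberg, B.~Lawrence and A.~Venkatesh, Sparsity of integral points on moduli spaces of varieties, arXiv:2109.01043.
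\bibitem{Ev} J.-H.~Evertse, On equations in $S$-units and the Thue--Mahler equation, {\it Invent. Math.} 75 (1984).
\bibitem{EF} J.-H.~Evertse and R.~G.~Ferretti, A further improvement of the Quantitative Subspace Theorem, {\it Ann. of Math.} 177 (2013).
\bibitem{Gr} G.-M.~Greuel, Der Gau\ss--Manin-Zusammenhang isolierter Singularit\"aten von vollst\"andigen Durchschnitten, {\it Math. Ann.} 214 (1975).
\bibitem{GS} G.-M.~Greuel and J.~Steenbrink, On the topology of smoothable singularities, {\it Proc. Sympos. Pure Math.} 40 (1983).
\bibitem{Gro} E.~K.~Grossman, On the residual finiteness of certain mapping class groups, {\it J. London Math. Soc.} 9 (1974).
\bibitem{JS} F.~Janbazi and A.~Shankar, Finiteness theorems for some representations of $\GL_3$, arXiv:2505.05641.
\bibitem{Ja} A.~Javanpeykar, Effectively computing integral points on the moduli of smooth quartic curves, arXiv:1604.05043.
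\bibitem{JL} A.~Javanpeykar and D.~Loughran, Complete intersections: moduli, Torelli, and good reduction, {\it Math. Ann.} 368 (2017).
\bibitem{vK} R.~von K\"anel, An effective proof of the hyperelliptic Shafarevich conjecture, {\it J. Th\'eor. Nombres Bordeaux} 26 (2014).
\bibitem{Ko1} J.~Koll\'ar, {\it Singularities of the minimal model program}, Cambridge, 2013.
\bibitem{Ko2} J.~Koll\'ar, {\it Families of varieties of general type}, Cambridge, 2023.
\bibitem{La} H.~Laufer, On rational singularities, {\it Amer. J. Math.} 94 (1972).
\bibitem{LV} B.~Lawrence and A.~Venkatesh, Diophantine problems and $p$-adic period mappings, {\it Invent. Math.} 221 (2020).
\bibitem{Le} A.~Levin, Generalizations of Siegel's and Picard's theorems, {\it Ann. of Math.} 170 (2009).
\bibitem{LL} Q.~Liu and D.~Lorenzini, Models of curves and finite covers, {\it Compositio Math.} 118 (1999).
\bibitem{LM} T.~Loher and D.~Masser, Uniformly counting points of bounded height, {\it Acta Arith.} 111 (2004).
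\bibitem{Ma} M.~Manetti, Normal degenerations of the complex projective plane, {\it J. Reine Angew. Math.} 419 (1991).
\bibitem{Mc} C.~T.~McMullen, From dynamics on surfaces to rational points on curves, {\it Bull. Amer. Math. Soc.} 37 (2000).
\bibitem{GIT} D.~Mumford, J.~Fogarty and F.~Kirwan, {\it Geometric invariant theory}, third edition, Springer, 1994.
\bibitem{Sc} W.~M.~Schmidt, Number fields of given degree and bounded discriminant, {\it Ast\'erisque} 228 (1995).
\bibitem{St} P.~F.~Stebe, Conjugacy separability of certain Fuchsian groups, {\it Trans. Amer. Math. Soc.} 163 (1972).
\end{thebibliography}

\end{document}
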